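\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ham}{\mathrm{Ham}}
\newcommand{\Hambar}{\overline{\mathrm{Ham}}}
\newcommand{\Hameo}{\mathrm{Hameo}}
\newcommand{\Cal}{\mathrm{Cal}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Pa}{\mathcal{P}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Db}{\overline{D}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[subsection]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{corol}[theo]{Corollary}
\newtheorem{definition}[theo]{Definition}
\newtheorem{question}[theo]{Question}
\theoremstyle{remark}
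\newtheorem{remark}[theo]{Remark}

\title{The Calabi invariant does not extend to Hamiltonian homeomorphisms in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
On exact symplectic manifolds of sufficiently large dimension, the Calabi homomorphism extends neither to the Oh--M\"uller group of hameomorphisms, nor to any other non-trivial normal subgroup of the $C^0$-closure of the Hamiltonian group. In dimension two, such extensions are known to exist.

The proof rests on a packing construction in which many coordinates share the same commutators. Its main external ingredient is Edtmair's smooth version of Banyaga's perfectness theorem.
\end{abstract}

\section{Introduction}
\subsection{The Calabi homomorphism}

Throughout, $(M,\omega)$ is a connected exact symplectic manifold of dimension $2n$. A compactly supported function $H$ on $[0,1]\times M$ generates an isotopy $(\phi_H^t)$ through the equation $\iota_{X_{H_t}}\omega=dH_t$. The maps $\phi_H=\phi_H^1$ form the group $\Ham_c(M)$. The formula
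$$\Cal(\phi_H)=\int_0^1\int_M H_t\,\omega^n\,dt$$
defines the \emph{Calabi homomorphism} $\Ham_c(M)\to\R$. Banyaga \cite{banyaga} proved that its kernel is simple.

Consider now Hamiltonians $H_\nu$ supported in a common compact set. The homeomorphisms which arise as uniform limits of the maps $\phi_{H_\nu}$ form a group $\Hambar_c(M)$. If the $H_\nu$ converge uniformly to a function $H$, and their isotopies converge uniformly to a path of homeomorphisms, this path is called a \emph{$C^0$-Hamiltonian isotopy} generated by $H$. The endpoints of such isotopies form the group $\Hameo(M)$ of Oh and M\"uller \cite{om}. It is a normal subgroup of $\Hambar_c(M)$.

\subsection{Question and result}

Humili\`ere \cite{hum} extended $\Cal$, in every dimension, to a group $G_3$. It consists of the symplectic homeomorphisms whose commutators with the Liouville flow form a $C^0$-Hamiltonian isotopy. He left open whether $G_3$ is normal. The strengthening of his theorem that one would like to have is the following.

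\begin{question}\label{q}
Does $\Cal$ extend to a normal subgroup of $\Hambar_c(M)$ containing $\Ham_c(M)$, for instance to $\Hameo(M)$?
\end{question}

For surfaces the answer is yes. Cristofaro-Gardiner, Humili\`ere, Mak, Seyfaddini and Smith extended $\Cal$ to $\Hameo$ \cite{chmss1}, and then, using the axiom of choice, to all compactly supported area preserving homeomorphisms of the disc \cite{chmss2}; see also \cite{es}. In higher dimensions the question has, to our knowledge, remained open. Usher \cite{usher} obtained a partial result for graphical diffeomorphisms, and Mak, Seyfaddini and Smith \cite{mss} discuss an approach through Weyl laws. We show that in large dimensions the answer is no.

\begin{theo}\label{main}
There is an integer $n_0$ with the following property. Let $n\geq n_0$, and let $\G$ be a non-trivial group of homeomorphisms of $M$ which is normalised by $\Hambar_c(M)$. Then
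$$\Ham_c(M)\subset[\G,\G].$$
In particular, $\Cal$ does not extend to a homomorphism $\G\to\R$.
\end{theo}

No continuity is required of the extension.

\begin{corol}\label{cor}
Let $n\geq n_0$, and let $B\subset\R^{2n}$ be an open ball.
\begin{enumerate}
\item $\Cal$ extends neither to $\Hameo(M)$ nor to $\Hambar_c(M)$.
\item The group $G_3$ contains no non-trivial subgroup normalised by $\Hambar_c(M)$. So it is not normal in the group of symplectic homeomorphisms, and it does not contain $\Hameo(M)$.
\item Some $C^0$-Hamiltonian isotopy of $B$ ends at the identity and is generated by a function with non-zero integral.
\item There is no sequence of $C^0$-continuous functions $\Ham_c(B)\to\R$, Lipschitz for Hofer's distance with a common constant, which converges pointwise to $\Cal$.
\end{enumerate}
\end{corol}

The first two assertions are immediate from Theorem \ref{main} and \cite{hum}. The other two are proved in Section \ref{sec loop}.

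\begin{remark}
Some restriction on the dimension is necessary, by the results on surfaces. Our $n_0$ depends on constants in \cite{edt1} which we have not estimated. We do not answer Question \ref{q} for $2\leq n<n_0$, and we do not decide whether $\Hambar_c(B)$ is simple.
\end{remark}

\subsection{Motivation and method}

An extension of $\Cal$ to $\Hameo(B)$ would imply that $\Hambar_c(B)$ is not simple. In dimension two, both the extension and the non-simplicity \cite{chs} come from spectral invariants which recover $\Cal$ asymptotically. Corollary \ref{cor} closes this route in large dimensions.

We will construct diffeomorphisms $\phi_r$, all with the same non-zero Calabi invariant, such that $\phi_r\phi_{r/2}^{-1}$ is a product of a \emph{bounded} number of commutators supported in a set which becomes thin as $r\to0$. An infinite product then does the rest. It is easy to write $\phi_r\phi_{r/2}^{-1}$ with very many commutators. To reduce their number, we need many disjoint Hamiltonian images of their support, and these are supplied by a packing theorem (Theorem \ref{packing}).

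The dimension enters as follows. A suitable commutator in $\C\times\C^m$ is dominated by two copies of a planar isotopy $\Theta$, whatever it does in the last $m$ coordinates. The isotopy $\Theta$ is itself a product of $k$ commutators, with $k$ an absolute constant. Now $m$ copies of $\Theta$ acting in different coordinates commute, so together they still form a product of $k$ commutators. They can therefore be traded for $2k$ copies of $\Theta$ at a larger scale. For large $m$ this is a gain, and it can be iterated.

Several ingredients are borrowed. The compression of commutators is due to Burago, Ivanov and Polterovich \cite{bip}. The subgraph of a Hamiltonian was used by Lalonde and McDuff \cite{lm}, and the planar rearrangements are those of Traynor \cite{traynor}. Edtmair \cite{edt2} introduced the use of perfectness to construct packings; see also \cite{openai}. The final infinite product is a classical device, applied to area preserving maps by Le Roux \cite{leroux}.

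\section{Three tools}

On $\C$ we put $I=\pi|z|^2$, and we write $D(a)=\{I<a\}$ and $\Db(a)$ for its closure. We set $[a,b]=aba^{-1}b^{-1}$. The least number of commutators of $\Ham_c(U)$ with product $\phi$ is denoted $\cl_U(\phi)$. The letters $C$ and $c$ stand for positive constants which may change from line to line.

Two standard facts will be used freely. First, two finite families of smooth closed discs in $D(a)$ with matching areas, both pairwise disjoint or both strictly nested, are related by an element of $\Ham_c(D(a))$. Second, if $g\in\Ham_c(Q)$ and $K$ is compact in an open set $F$, then $\Id\times g$ agrees on $K\times Q$ with an element of $\Ham_c(F\times Q)$, obtained by cutting off the Hamiltonian.

\subsection{Compressing commutators}

\begin{definition}
A subset $X$ of an open set $Q$ has a \textnormal{chain of length $N$ in $Q$} if there is $g\in\Ham_c(Q)$ such that $X,g(X),\dots,g^{N-1}(X)$ are pairwise disjoint.
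\end{definition}

If a compact set has a chain of length $N$, so does a small neighbourhood of it.

\begin{lemma}[\cite{bip}]\label{bip}
Let $F$ be an open subset of some $\C^e$. If an open set $U$ has a chain of length $N$ in $Q$, then for $\phi\in\Ham_c(F\times U)$,
\begin{equation}\label{eq chain}
\cl_{F\times Q}(\phi)\leq 2+\frac4N\,\cl_{F\times U}(\phi).
\end{equation}
If $P=D(a_1)\times\dots\times D(a_d)$ with all $a_i\leq R$, then for $\phi\in\Ham_c(F\times P)$,
\begin{equation}\label{eq poly}
\cl_{F\times D(R)^d}(\phi)\leq C_d\Big(1+\frac{a_1\cdots a_d}{R^d}\,\cl_{F\times P}(\phi)\Big).
\end{equation}
\end{lemma}

\begin{proof}
For (\ref{eq chain}) we may assume $N\geq2$. It suffices to write a product $\phi=\phi_1\cdots\phi_{N-1}$ of $N-1$ commutators as a product of two. Cut off $g$ in the direction of $F$, and put $E(h_0,\dots,h_{N-1})=\prod_i g^ih_ig^{-i}$. The factors have disjoint supports. Let $h=E(\psi_0,\dots,\psi_{N-1})$, where $\psi_i=\phi_{i+1}\cdots\phi_{N-1}$ and $\psi_{N-1}=\Id$. Then
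$$\phi=[h,g]\,E(\Id,\phi_1,\dots,\phi_{N-1}),$$
and the last factor is one commutator.

A compact subset of $D(a)$ has a chain of length $\lfloor R/a\rfloor\geq R/2a$ in $D(R)$. Applying (\ref{eq chain}) in each variable gives (\ref{eq poly}).
\end{proof}

\subsection{Planar paths and their stabilisations}

Let $\Pa(U)$ be the group, under pointwise composition, of the paths $\alpha=(\phi_H^t)_{t\in[0,1]}$ with $H$ compactly supported in $U$. Put $\|\alpha\|=\max|H|$. This norm is subadditive and $\|\alpha^{-1}\|=\|\alpha\|$.

Fix a smooth function $\rho$ on $[0,1]$ with $\rho=0$ on $[0,\frac12]$, $\rho'>0$ on $(\frac12,1)$, $\rho(\frac34)=\frac12$ and $\rho(1)=1$. For an autonomous Hamiltonian $f$, let $\la f\ra$ be the path $t\mapsto\phi_f^{\rho(t)}$.

Let $\alpha\in\Pa(\C)$ be generated by $H$, and let $\mu:\C^e\to[0,1]$ be smooth with compact support. The \emph{stabilisation} $\alpha^\mu\in\Pa(\C\times\C^e)$ is the path generated by $\mu(x)H_{t\mu(x)}(z)$. It preserves $\mu$ and acts on $z$ by $\alpha_{t\mu(x)}$. By the composition formula for Hamiltonians, $\alpha\mapsto\alpha^\mu$ is therefore a homomorphism. It does not increase norms, and $\la f\ra^\mu$ ends at $\phi_{f\rho(\mu)}$.

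We need the two-dimensional case of the following result.

\begin{theo}[Edtmair, {\cite[Corollary 1.6]{edt1}}]\label{edtmair}
Let $U\Subset V$ be connected open subsets of $\C$. There are a neighbourhood $\mathcal N$ of the identity in $\ker\Cal\subset\Ham_c(U)$, for the $C^\infty$ topology, and finitely many maps $u_i,v_i:\mathcal N\to\Ham_c(V)$ such that $\phi=\prod_i[u_i(\phi),v_i(\phi)]$ for all $\phi\in\mathcal N$. The values of these maps are supported in $\overline U$, and they take smooth families to smooth families.
\end{theo}

\begin{lemma}\label{smooth}
Let $V\subset\C$ be an open disc or annulus, and let $K\subset V$ be compact. There are $\ell,k,c,C$ with the following property. If $f$ is supported in $K$, $\int f=0$ and $\|f\|_{C^\ell}\leq c$, then $\la f\ra$ is a product of $k$ commutators of elements of $\Pa(V)$ of norm at most $C$.
\end{lemma}

\begin{proof}
Choose $U\supset K$, and $\ell,c$ such that $\phi_f\in\mathcal N$ for all such $f$. Let $a_i'$ be a fixed path which goes from $\Id$ to $u_i(\Id)$ before time $\frac12$ and then stays constant. Let $a_i$ agree with $a_i'$ up to time $\frac12$, and with $u_i(\phi_f^{\rho(t)})$ afterwards. Define $b_i',b_i$ likewise from $v_i$. Then
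$$\la f\ra=\prod_i[a_i,b_i]\ \Big(\prod_i[a_i',b_i']\Big)^{-1}.$$
After increasing $\ell$ and decreasing $c$, the norms of $a_i,b_i$ are bounded. Indeed, otherwise they are unbounded along a sequence $f_\nu\to0$ in $C^\infty$. A rapidly converging subsequence lies on a smooth compact arc of admissible functions \cite[\S2.8]{km}. Along this arc the paths vary smoothly, a contradiction.
\end{proof}

From now on, $\ell\geq1$ is an integer which works for both pairs $\Db(1)\subset D(2)$ and $\Db(4)\subset D(5)$. It is an absolute constant.

\begin{lemma}\label{product}
Let $u\in C_c^\infty(D(1))$ satisfy $\int u=0$, and let $g\in C_c^\infty(F)$ with $F\subset\C^e$ open. Then
$$\cl_{D(2)\times F}(\phi_{u\otimes g})\leq C\big(1+\|u\|_{C^\ell}\|g\|_{C^0}\big),$$
where $C$ is absolute.
\end{lemma}

\begin{proof}
By taking a root of $\phi_{u\otimes g}$, we may assume $\|u\|_{C^\ell}\leq c$ and $|g|<\frac12$. Choose $\mu_2:F\to[0,1]$ with compact support, equal to $\frac34$ near $\supp g$. Let $\mu_1$ equal $\rho^{-1}(\frac12+g)$ near $\supp g$, and $\mu_2$ elsewhere. Then $\{\mu_1,\mu_2\}=0$ and $\rho(\mu_1)-\rho(\mu_2)=g$. So $\phi_{u\otimes g}$ is the endpoint of $\la u\ra^{\mu_1}(\la u\ra^{\mu_2})^{-1}$, and Lemma \ref{smooth} applies.
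\end{proof}

\subsection{Subgraphs}

Let $P\subset\C^e$ be open, and let $H^\sigma$, $\sigma\in[0,1]$, be a smooth family of Hamiltonians compactly supported in $(0,T)\times P$, with flows $\psi^\sigma_t$. The path $\sigma\mapsto\psi_T^\sigma$ is generated by the function $F^\sigma$ given by the standard formula
\begin{equation}\label{variation}
F^\sigma\circ\psi_T^\sigma=\int_0^T\partial_\sigma H_t^\sigma\circ\psi_t^\sigma\,dt.
\end{equation}
Equip $P\times\R^2$, with coordinates $(x,t,h)$, with the form $\omega+dh\wedge dt$. Put $\Sigma(H)=\{h\leq H_t(x)\}$. The next lemma is a monotone variant of a familiar one \cite{lm,edt2}.

\begin{lemma}\label{subgraph}
Suppose that $F^\sigma\geq0$ and $|H^\sigma|<h_0$ for all $\sigma$. Then some element of $\Ham_c\big(P\times(0,T)\times(-h_0,h_0)\big)$ maps $\Sigma(H^0)$ into $\Sigma(H^1)$.
\end{lemma}

\begin{proof}
Let $\zeta$ be non-decreasing, equal to $0$ near $0$ and to $1$ near $T$. Define $K^\sigma$, compactly supported in $(0,T)\times P$, by
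$$K_t^\sigma\circ\psi_t^\sigma=\int_0^t\partial_\sigma H_s^\sigma\circ\psi_s^\sigma\,ds-\zeta(t)\,F^\sigma\circ\psi_T^\sigma.$$
As a function on $P\times\R^2$, it has Hamiltonian vector field $X_{K_t^\sigma}+\partial_tK^\sigma\,\partial_h$. Along the isotopy it generates, the $\sigma$-derivative of $H^\sigma-h$ is
$$\partial_\sigma H^\sigma-\partial_tK^\sigma-dK_t^\sigma(X_{H^\sigma_t})=\zeta'(t)\,F^\sigma\circ\psi_T^\sigma\circ(\psi_t^\sigma)^{-1}\geq0.$$
Multiply $K^\sigma$ by a function of $h$ supported in $(-h_0,h_0)$ and equal to $1$ near $[-\max|H^\sigma|,\max|H^\sigma|]$ for all $\sigma$. The inequality persists near $\{h=H^\sigma\}$, so no trajectory leaves $\Sigma(H^\sigma)$.
\end{proof}

\section{A packing theorem}
\subsection{Statement}

\begin{theo}\label{packing}
For every $\theta>0$ and every sufficiently large $d$, there is a constant $C$ with the following property. Let $\Gamma\subset\Db(1)$ be compact and non-empty, let $0<w\leq\frac12$, and let $\eps$ be the area of the $w$-neighbourhood of $\Gamma$. Then $\Gamma\times\Db(1)^{d-1}$ has a chain of length $N$ in a polydisc $D(a_1)\times\dots\times D(a_d)$, where
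$$a_i\leq Cw^{-\theta}\qquad\text{and}\qquad N\geq\frac{w^\theta}{C\eps}\,a_1\cdots a_d.$$
\end{theo}

Up to the factor $w^\theta/C$, this is the number of copies of the thickened set that its volume would allow. The proof occupies the rest of this section.

\subsection{A construction in the plane}

It is essential that the constants in the next statement do not depend on $\eta$.

\begin{prop}\label{plane}
There are constants $k$ and $C_0\geq3$ such that, for every $\eta\in(0,\frac12)$, there exist smooth functions $\chi,G,G_+,G_-$ on $\C$ with the following properties.
\begin{enumerate}
\item $0\leq\chi\leq1$, $\supp\chi\subset D(1)$, and $\chi=1$ on $D(1-\eta)$.
\item $G$ and $G_\pm$ are supported in $D(C_0)$ and bounded by $C_0$, and they satisfy $G_--\eta\leq G\leq G_++\eta$.
\item $\{G_\pm,\chi\}=0$, and $\phi_G$ displaces $\supp\chi$.
\item The path $\Theta=\la G_+\ra\la G_-\ra^{-1}$ is a product of $k$ commutators of elements of $\Pa(D(C_0))$ of norm at most $C_0$.
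\end{enumerate}
\end{prop}

\begin{proof}
\emph{Smoothed cones.} Fix a smooth function $\xi$ on $\R$ with $\xi(x)=0$ for $x\leq1$, $\xi(x)=x$ for $x\geq2$, and $\int_0^2\xi=2$. For $a\in\{1,2\}$ and $\nu\geq2$ put
$$c_{a,\nu}=2^{-\nu}\xi\big(2^\nu(a-I)\big).$$
This function is supported in $\Db(a-2^{-\nu})$ and equals $a-I$ on $\Db(a-2^{1-\nu})$. It differs from $\max(a-I,0)$ by $O(2^{-\nu})$, and its integral is $a^2/2$.

We claim that $\la c_{a,\nu}-c_{a,2}\ra$ is a product of a bounded number of commutators of paths of bounded norm in $D(2)$, uniformly in $\nu$. The function $\kappa(x)=\frac12\xi(2x)-\xi(x)$ is supported in $[\frac12,2]$ and has integral zero, and
$$c_{a,\nu}-c_{a,2}=\sum_{j=2}^{\nu-1}2^{-j}\kappa\big(2^j(a-I)\big).$$
By Lemma \ref{smooth}, applied to a root, $\la\kappa(I)\ra$ is a product of commutators in the annulus $\{\frac13<I<3\}$. In action-angle coordinates, the map $(I,\vartheta)\mapsto(a-2^{-j}I,-\vartheta)$ multiplies $\omega$ by $2^{-j}$. It carries this factorisation to one for the $j$-th term of the sum, with norms multiplied by $2^{-j}$. The image annuli are disjoint when the $j$ are congruent modulo $4$. Factorisations with disjoint supports merge into a single one, and the claim follows.

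\emph{The functions.} Let $\delta=2^{-\nu}$ be small compared with $\eta$, and let $g=\max(1-I/2,0)$. Let $D^\pm$ be the open upper and lower halves of $D(2)$. For $0<t\leq1$, the sets
$$\Omega^1_t=D^+\cap\{I<2t\},\quad\Omega^2_t=D^-\cap\{I<2t\},\quad\Omega^3_t=D^+\cap\{I>2-2t\}$$
form three increasing families of topological discs of area $t$. There are $e_1,e_2,e_3\in\Ham_c(D(3))$ with $e_i(\Db(t-\delta))\subset\Omega_t^i$ for $\delta<t\leq1$. To get them, choose nested smooth discs of area $t-\delta/2$ in $\Omega_t^i$, for $t\in\{\delta,\frac32\delta,\dots,1\}$, and map round discs onto them. The functions $h_i=c_{1,\nu}\circ e_i^{-1}$ are supported in $\Omega_1^i$ and satisfy
$$h_1+h_2\leq g+O(\delta),\qquad h_3\leq1-g+O(\delta).$$

Choose smooth closed discs $B'\subset\operatorname{int}B$ in $D^+$, with $B'$ containing $e_1(\Db(1-\delta))$ and $e_3(\Db(1-\delta))$. Let $\chi$ be a cut-off function supported in $B$ and equal to $1$ on $B'$. Take $\nu'\geq\nu$ so large that $\operatorname{area}(B)<1-2^{1-\nu'}$ and $B\subset D(2-2^{1-\nu'})$.

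For $0\leq t\leq1$, the set $\overline{D^+}\cup\Db(2t)$ is a closed topological disc of area $1+t$. Approximating these discs from outside, we find in the same way $e_4\in\Ham_c(D(3))$ with
$$B\subset e_4\big(D(1-2^{1-\nu'})\big),\qquad\overline{D^+}\cup\Db(2t)\subset e_4\big(\Db(1+t+\delta)\big).$$
Then $h_4=(c_{2,\nu'}-c_{1,\nu'})\circ e_4^{-1}$ equals $1$ on $B$, and $h_4\geq g-O(\delta)$ everywhere. Put
$$G=\tfrac12c_{2,\nu'},\qquad G_-=h_1+h_2,\qquad G_+=h_4-h_3.$$
Property 2 follows from the inequalities above. On $B\setminus B'$ we have $G_-=0$ and $G_+=1$, and $\phi_G=-\Id$ on $B$. This gives property 3.

\emph{The commutators.} Fix a path $\gamma$, constant after time $\frac12$, whose endpoint displaces $D(3)$. The path $\bar e_i=(t\mapsto[e_i,\gamma_t])$ has norm at most $2\|\gamma\|$. After time $\frac12$ it agrees with $e_i$ on $D(3)$. Hence $\la f\circ e_i^{-1}\ra=\bar e_i\la f\ra\bar e_i^{-1}$ for every $f$ supported in $D(3)$. Now
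$$\Theta=\la h_4\ra\la h_3\ra^{-1}\la h_2\ra^{-1}\la h_1\ra^{-1}.$$
So $\Theta$ is the product of four commutators of paths of bounded norm and of $\la c_{2,\nu'}-c_{1,\nu'}-3c_{1,\nu}\ra$. By the claim, this last path can be replaced with $\la c_{2,2}-4c_{1,2}\ra$, at the cost of boundedly many such commutators. The function $c_{2,2}-4c_{1,2}$ is fixed and has integral zero, so Lemma \ref{smooth}, applied to a root, gives property 4.

Finally, conjugate everything by an element of $\Ham_c(D(3))$ which takes $B$ and $B'$ to round centred discs. This gives property 1.
\end{proof}

\subsection{The induction on scales}

Increase $k$ so that it also works in Lemma \ref{smooth} for $\Db(4)\subset D(5)$, and fix an integer $p\geq2C_0$. Both $k$ and $p$ are absolute constants. Write $d=m+2$, and put
$$\Lambda=2^{1/m}p,\qquad R_j=10\Lambda^j,\qquad P_j=D(R_j)^{m+1}.$$
The coordinates on $P_j$ are $z_0,\dots,z_m$. Apply Proposition \ref{plane} with $\eta$ so small that $(1-\eta)\Lambda>p$. Put
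$$\chi_j(z)=\chi(z/\sqrt{R_j}),\qquad\mu_j=\chi_j(z_1)\cdots\chi_j(z_m).$$

Let $\Gamma,w,\eps$ be as in Theorem \ref{packing}, so that $\pi w^2\leq\eps\leq4$. Choose $f$ supported in the $w$-neighbourhood of $\Gamma$, with $0\leq f\leq2$, $f=2$ on $\Gamma$, and $\|f\|_{C^\ell}\leq Cw^{-\ell}$. Subtracting a multiple of a fixed bump function, we get $f_0\geq f-C\eps$, supported in $D(4)$, with $\int f_0=0$. Lemma \ref{smooth} applies to $t_0f_0$, where $t_0=cw^\ell\leq\frac14$.

Let $\Theta_0=\la t_0f_0\ra$, and let $\Theta_{j+1}$ be the conjugate of $\Theta$ by the dilation of ratio $\sqrt{R_j}$. Each $\Theta_j$ is a product of $k$ commutators of elements of $\Pa(D(R_j/2))$ of norm at most $CR_j$. Letting it act on $z_0$, we define
$$W_j=\Theta_j^{\mu_j}\in\Pa(P_j).$$

For each $j$, fix $p$ elements of $\Ham_c(D(R_{j+1}))$, the first being the identity, which send $D(R_j)$ to disjoint subsets of $D((1-\eta)R_{j+1})$. Composing them gives $p^j$ disjoint copies of $D(R_0)$ in $D(R_j)$. The products of $m+1$ such copies are disjoint copies of $P_0$ in $P_j$. A \emph{source of type $i$} is the function $f(z_0)\rho(\mu_0)$, with $z_0$ and $z_i$ exchanged, transported to one of these copies of $P_0$. Distinct sources of the same type have disjoint supports.

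\begin{definition}
A \textnormal{process} in $P_j$ is a smooth family $(\alpha^\sigma)_{\sigma\in[0,1]}$ in $\Pa(P_j)$, together with smooth non-negative functions $\lambda(\sigma)$ and $\tau_S(\sigma)$, one for each source $S$, such that the Hamiltonian $F^\sigma$ of the path of endpoints $\sigma\mapsto\alpha_1^\sigma$ satisfies
$$F^\sigma\geq\sum_S\tau_S(\sigma)S-\lambda(\sigma).$$
Its \textnormal{size} is $\max_\sigma\|\alpha^\sigma\|$, its \textnormal{yield} is $\sum_S\int\tau_S$, and its \textnormal{loss} is $\int\lambda$.
\end{definition}

Processes can be concatenated, after a reparametrisation of $\sigma$; yields and losses then add. Multiplying a process on the right by a fixed path does not change $F^\sigma$. A process with zero yield can also be multiplied on the left by a fixed path, or replaced with $\sigma\mapsto(\alpha^{1-\sigma})^{-1}$, without changing its loss.

\begin{prop}\label{induction}
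For every $j\geq0$ there is a process in $P_j$ from the trivial path to $W_j^{(2k)^j}$, with
$$\text{yield}=t_0(mp^m)^j,\quad\text{size}\leq C_m(2k\Lambda)^j,\quad\text{loss}\leq Cm^jt_0\eps+C_{m,j}\,\eta.$$
\end{prop}

\begin{proof}
For $j=0$, take $\alpha^\sigma=\la\sigma t_0f_0\ra^{\mu_0}$, for which $F^\sigma=t_0f_0\rho(\mu_0)$. Assume that the process is constructed for $j$, and write $q=(2k)^j$.

\emph{Step 1: sharing the commutators.} For $1\leq i\leq m$, exchange $z_0$ and $z_i$ in $W_j$. Transport the result to each of the $p^m$ copies of $D(R_j)^m$ in the variables $z_1,\dots,z_m$, leaving $z_0$ unchanged. Let $V_i$ be the product of these $p^m$ paths. Running the corresponding copies of our process simultaneously gives a process from the trivial path to $V_i^q$. The supports are disjoint, so the size and the loss are unchanged, while the yield is multiplied by $p^m$.

Run these $m$ processes in turn, each multiplied on the right by the result of the preceding ones. We reach $V_m^q\cdots V_1^q$. The yield has been multiplied by $mp^m$ and the loss by $m$. The size has increased by at most $C_mqR_j$.

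Each copy of $W_j$ is a product of $k$ commutators. In the coordinates of its copy of $P_j$, their entries have Hamiltonians of the form
$$\mu\,H_{t\mu}(z_i),\qquad\mu=\prod_{i'\neq i}\chi_j(z_{i'}),\qquad\supp H_t\subset D(R_j/2).$$
Two such Hamiltonians with distinct indices $i,i'$ Poisson commute, at all pairs of times. Indeed, near a point common to their supports we have $\chi_j(z_i)=\chi_j(z_{i'})=1$. There the first depends only on $z_i$ and on the values of $\chi_j$ in the remaining $m-1$ variables, and the second only on $z_{i'}$ and on the same values. Entries in different copies of $P_j$ have disjoint supports. Consequently
$$V_m^q\cdots V_1^q=\Big(\prod_{s=1}^k[A_s,B_s]\Big)^q,$$
where $\|A_s\|,\|B_s\|\leq CmR_j$. The Hamiltonians of $A_s$ and $B_s$ depend on $z_0$ only through $\chi_j(z_0)$. They are supported in
$$Y=\supp\chi_j\times D((1-\eta)R_{j+1})^m,$$
where $\mu_{j+1}=1$.

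\emph{Step 2: dominating one commutator.} Let $(A,B)$ be one of the pairs $(A_s,B_s)$. Let $u,v_+,v_-$ be the paths $\la G\ra,\la G_+\ra,\la G_-\ra$, conjugated by the dilation of ratio $\sqrt{R_j}$ and stabilised by $\mu_{j+1}$. Then $W_{j+1}=v_+v_-^{-1}$. By property 3, the paths $v_\pm$ commute with $A$ and $B$, and $u_1$ displaces $Y$. In particular $[A_t,[B_t,u_1]]=[A_t,B_t]$. So the family
$$\alpha^\sigma_t=\big[A_t,[B_t,u_{1-\sigma+\sigma t}]\big]$$
is a homotopy with fixed endpoints from $[A,B]$ to
$$[A,[B,u]]=A\,B\,u\,B^{-1}u^{-1}A^{-1}\,u\,B\,u^{-1}B^{-1}.$$
By property 2 and formula (\ref{variation}), linear interpolation of the Hamiltonians gives processes from $u$ to $v_+$ and from $v_-$ to $u$, with zero yield and loss at most $C\eta R_j$. Use them to replace each $u$ in this word with $v_+$, and each $u^{-1}$ with $v_-^{-1}$. The letters $A$ and $B$ now cancel, and we are left with $(v_+v_-^{-1})^2=W_{j+1}^2$. All intermediate paths have norm at most $CmR_j$.

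Apply Step 2 in turn to the $kq$ commutators of Step 1. We reach $W_{j+1}^{2kq}$, through paths of norm at most $C_mqR_j$, with an additional loss of at most $CkqR_j\eta$. The three estimates follow by induction.
\end{proof}

\subsection{From a process to a chain}

\begin{lemma}\label{stack}
Suppose that a process in $P_j$ has size and loss at most $L$, where $L\geq1$, and yield $y$. Then $\Gamma\times\Db(1)^{m+1}$ has a chain of length at least $y/(m+1)$ in $P_j\times D(CL)$, where $C$ is absolute.
\end{lemma}

\begin{proof}
Let $\beta:P_j\to[0,1]$ have compact support and equal $1$ near the supports of the process and of the sources. Multiplying $\alpha^\sigma_t$ on the left by the flow of $\beta$ at time $t\int_0^\sigma\lambda$ removes the loss, and the size stays below $2L$. Sources are non-negative, so we may keep only those of one type, carrying a yield of at least $y/(m+1)$. After permuting the coordinates, this is the type $0$. The remaining sources have disjoint supports. Each source $S$ equals $2$ on a set $X_S$ which is Hamiltonian isotopic in $P_j$ to $X'=\Gamma\times\Db(1)^m$.

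\emph{Filling a subgraph.} Fix a bump function $b\geq0$ supported in $(1,2)$, with $\int b=1$. Given $\sigma$ and numbers $r_S\in[0,1]$, define a Hamiltonian $H$ on $[0,2]\times P_j$ as follows. On $[0,1]$ it generates $\alpha^\sigma$, reparametrised so as to be stationary near $0$ and $1$. On $[1,2]$ it equals $b(t)\sum r_SS$. We always have $|H|<h_0$, for some $h_0\leq CL$. Put
$$Q=P_j\times(0,2)\times(-h_0,h_0+3),\qquad X=X'\times\Delta,$$
where $\Delta$ is a smooth closed disc of area $1$ in $(1,2)\times(h_0,h_0+3)$. We use two operations.

In the first, $\sigma$ increases and each $r_S$ decreases at the rate $\tau_S(\sigma)$. The time-two map of $H$ is $\phi_{\sum r_SS}\circ\alpha_1^\sigma$. It moves with the Hamiltonian
$$\Big(F^\sigma-\sum\tau_SS\Big)\circ\phi_{\sum r_SS}^{-1}\geq0.$$
By Lemma \ref{subgraph}, an element of $\Ham_c(Q)$ fixing $X$ maps the old subgraph $\Sigma(H)$ into the new one.

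The second operation is performed whenever some $r_S$ equals $0$. Move $X$ to $X_S\times\Delta$, staying in $\{h>h_0\}$. Then move $\Delta$, within $\{1<t<2,\ h>0\}$, into the region $\{0<h<2b(t)\}$, which has area $2$. Since $r_S=0$, this motion avoids $\Sigma(H)$, so it is induced by an element of $\Ham_c(Q)$ fixing $\Sigma(H)$. Now set $r_S=1$. The new subgraph contains both the old one and the image of $X$.

Start with $\sigma=0$ and all $r_S=0$, and continue until $\sigma=1$. The second operation occurs $N\geq y/(m+1)$ times. Let $\Psi_\nu\in\Ham_c(Q)$ be the map of its $\nu$-th occurrence, composed with the map of the first operation just before it, if any. For $1\leq i\leq\nu\leq N$, the embedding
$$x_i^\nu=\Psi_\nu\cdots\Psi_i|_X$$
takes values in a subgraph, hence in $\{h<h_0\}$. As $X\subset\{h>h_0\}$, the images of $x_1^\nu,\dots,x_\nu^\nu$ are pairwise disjoint.

\emph{Shifting the copies.} Let $\mathsf T$ be the translation $t\mapsto t+2$, and put
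$$\Psi'_\nu=\mathsf T\Psi_\nu\mathsf T^{-1},\qquad\widehat Q=P_j\times(0,4)\times(-h_0,h_0+3).$$
Choose $v\in\Ham_c(\widehat Q\cap\{h>h_0\})$ equal to $\mathsf T$ on $X$, and define
$$\Pi_\nu=(\Psi'_\nu\,v\,\Psi_1^{-1})\cdots(\Psi'_2\,v\,\Psi_{\nu-1}^{-1})(\Psi'_1\,v\,\Psi_\nu^{-1}).$$
Each bracket takes out the copy of $X$ most recently inserted in $Q$, and inserts it in $\mathsf T(Q)$. Thus $\Pi_\nu\circ x_i^\nu=\mathsf T\circ x^\nu_{\nu+1-i}$. It follows that
$$g=\Pi_N^{-1}\,\Psi'_N\,\Pi_{N-1}\,\Psi_N^{-1}$$
satisfies $g\circ x_i^N=x_{i+1}^N$ for $i<N$. Conjugating $g$ by $\Psi_N\cdots\Psi_1$, we get a chain of length $N$ for $X$ in $\widehat Q$. Finally, the rectangle $(0,4)\times(-h_0,h_0+3)$ embeds symplectically in $D(CL)$, with $\Delta$ sent to $\Db(1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{packing}]
Put $K_0=16kp^2$, an absolute constant, and let $m$ be so large that $(\ell+2)\log K_0\leq\theta\log m$. Constants may now depend on $m$. Let $j\geq0$ be the largest integer with $m^jt_0\eps\leq1$. Since $t_0\eps\geq cw^{\ell+2}$, we have
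$$K_0^j\leq(t_0\eps)^{-\log K_0/\log m}\leq Cw^{-\theta}.$$
Choose $\eta$ so small that $C_{m,j}\eta\leq1$ in Proposition \ref{induction}. Lemma \ref{stack} then gives a chain of length
$$N\geq\frac{t_0m^jp^{mj}}{m+1}\geq\frac{p^{mj}}{C\eps}$$
in $D(R_j)^{m+1}\times D(C(2k\Lambda)^j)$. Recall that $\Lambda\leq2p$ and $\Lambda^m=2p^m$. So each factor of this polydisc has area at most $CK_0^j$, and the product of the areas is at most
$$C(2k\Lambda^{m+2})^j\leq CK_0^j\,p^{mj}\leq Cw^{-\theta}p^{mj}.\qedhere$$
\end{proof}

\section{Proof of the main theorem}

Put $\theta=1/(8\ell+16)$. Let $n_0\geq3$ be such that Theorem \ref{packing} holds, with this $\theta$, for all $d\geq n_0-1$. Fix $n\geq n_0$. Constants may now depend on $n$.

\subsection{Changing the scale at bounded cost}

Choose a radial function $y\in C_c^\infty(D(1))$ with $\int y=1$. For $0<r\leq1$ put
$$y_r(z)=r^{-1}y(z/\sqrt r),\qquad\delta_r=y_r-y_{r/2},\qquad V_r=D(2)\times D(r^{1/n})^{n-1}.$$

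\begin{lemma}\label{two}
Let $u$ be $y_1-y_r$ or $\delta_r$. Let $g=g_3\otimes\dots\otimes g_n$, where each $g_i$ is $y_{r/2}$ or $\delta_r$. For all small $r$,
$$\cl_{V_r}(\phi_{u\otimes\delta_r\otimes g})\leq C.$$
\end{lemma}

\begin{proof}
Put $J=\lceil r^{-\ell-2}\rceil$ and $w=J^{-4}$. We first split $\delta_1$ into three parts.

The circles $\{I=i/J\}$, $1\leq i\leq J$, and one radius form a graph of length at most $CJ$. It cuts $D(1)$ into $J$ cells, each a topological disc of area $1/J$. Let $c_i$ be the mean of $\delta_1$ on the $i$-th cell, so that $\sum c_i=0$. Let $\Gamma$ be the set of points of $\Db(1)$ at distance at most $w$ from the graph. Its $w$-neighbourhood has area $\eps\leq CJw$.

Choose smooth closed discs $B_i$ of equal area, one in each cell, such that the closure of $D(1)\setminus\Gamma$ lies in the union of their interiors. Choose $\gamma\in\Ham_c(D(1))$ with $\gamma(B_i)=B_{i+1}$ for $i<J$. There is a cut-off function $x_1$ supported in $B_1$ such that each $x_i=x_1\circ\gamma^{1-i}$ equals $1$ on $B_i\setminus\Gamma$. There is also a radial function $\delta^*\in C_c^\infty(D(1))$, equal to $c_i$ on $B_i$, with $|\delta_1-\delta^*|\leq C/J$. Put
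$$\delta^{a}=\delta_1-\delta^*,\qquad\delta^{b}=\sum c_ix_i,\qquad\delta^{c}=\delta^*-\delta^{b}.$$
Then $\{\delta^a,\delta^*\}=0$ and $\{\delta^b,\delta^c\}=0$. Rescale these functions in the same way as $y$. The map $\phi_{u\otimes\delta_r\otimes g}$ is then the product of the three maps $\phi^a,\phi^b,\phi^c$ generated by $u\otimes\delta^a_r\otimes g$, $u\otimes\delta^b_r\otimes g$ and $u\otimes\delta^c_r\otimes g$. We will use the bounds
$$\|u\|_{C^\ell}\leq Cr^{-\ell-1},\qquad|g|\leq Cr^{2-n},\qquad(r/r^{1/n})^{n-1}\leq r^{n-2}.$$

By Lemma \ref{product}, $\phi^a$ is a product of at most $C(1+r^{-n-\ell}/J)$ commutators in $D(2)\times D(r)^{n-1}$. By (\ref{eq poly}),
$$\cl_{V_r}(\phi^a)\leq C(1+r^{-\ell-2}/J)\leq C.$$

We have $\delta^b=s-s\circ\gamma^{-1}$, where $s=\sum_{i<J}(c_1+\dots+c_i)x_i$, and these two terms Poisson commute. So $\phi^b$ is a single commutator in $V_r$.

The function $\delta^c$ is supported in $\Gamma$ and bounded by $C$. By Lemma \ref{product}, $\phi^c$ is a product of at most $Cr^{-n-\ell}$ commutators in $D(2)\times U$, where $U$ is any neighbourhood of $\sqrt r\,(\Gamma\times\Db(1)^{n-2})$. By Theorem \ref{packing}, rescaled, we can choose $U$ with a chain of length $N$ in $\prod D(ra_i)$, where
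$$\frac{a_1\cdots a_{n-1}}N\leq CJw^{1-\theta},\qquad ra_i\leq CrJ^{4\theta}\leq Cr^{1/2}\leq r^{1/n}.$$
Applying (\ref{eq chain}) and then (\ref{eq poly}), we obtain
$$\cl_{V_r}(\phi^c)\leq C\big(1+r^{-n-\ell}\,r^{n-2}\,Jw^{1-\theta}\big)\leq C\big(1+J^2w^{1/2}\big)\leq C.\qedhere$$
\end{proof}

Let $\phi_r$ be the time-one map of
$$H_r=n\,y_1\otimes y_r^{\otimes(n-1)}-(n-1)\,y_r^{\otimes n}.$$
This function is supported in $V_r$ and has Lebesgue integral $1$, so $\Cal(\phi_r)=n!$. The coefficients are chosen to make $H_r-H_{r/2}$ of second order in the differences.

\begin{prop}\label{scale}
For all small $r$, we have $\cl_{V_r}(\phi_r\phi_{r/2}^{-1})\leq C$.
\end{prop}

\begin{proof}
Write $\bar y=y_{r/2}$. Then
\begin{align*}
H_r-H_{r/2}={}&n\,(y_1-y_r)\otimes\big(y_r^{\otimes(n-1)}-\bar y^{\otimes(n-1)}\big)\\
&+\big(y_r^{\otimes n}-n\,y_r\otimes\bar y^{\otimes(n-1)}+(n-1)\bar y^{\otimes n}\big).
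\end{align*}
Substitute $y_r=\bar y+\delta_r$ in the two large brackets and expand. All the resulting terms are radial in each variable, so their flows commute, and their number depends only on $n$.

Each term of the first line is covered by Lemma \ref{two}, after a permutation of $z_2,\dots,z_n$. The second line is a sum of monomials containing $\delta_r$ at least twice, and of differences $T_i-T_1$, where $T_i$ has $\delta_r$ in position $i$ and $\bar y$ elsewhere. These terms are supported in $D(r)^n$. For small $r$, every permutation of the coordinates agrees on $D(r)^n$ with an element of $\Ham_c(V_r)$, because $U(n)$ is connected and preserves balls. So the monomials are also covered by Lemma \ref{two}, and each $\phi_{T_i-T_1}$ is one commutator.
\end{proof}

\subsection{Passing to the limit}

As $r\to0$, the sets $V_r$ shrink to the disc $Z=\Db(2)\times\{0\}$. We need to collapse this disc to a point. This is a simple instance of the flexibility of symplectic discs studied in \cite{bo}.

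\begin{lemma}\label{collapse}
There is a symplectic embedding $\Phi:\C^n\setminus Z\to\C^n$ such that $\Phi(x)$ has a limit as $x$ approaches $Z$.
\end{lemma}

\begin{proof}
We first show that, for any neighbourhood $O$ of $Z$, some element of $\Ham_c(O)$ maps $Z$ as close to the origin as we wish. The map
$$\beta(x+iy)=\sqrt{\frac{2+x}{\pi L}}\;e^{2\pi iLy}$$
is an area preserving immersion of $\Db(2)$ in $\C$, with small image when $L$ is large. Hence the maps
$$z\mapsto(z\cos t,\ \beta(z)\sin t,\ 0,\dots,0),\qquad0\leq t<\pi/2,$$
are symplectic embeddings of $\Db(2)$ in $O$. An isotopy of symplectic embeddings of a disc extends to a Hamiltonian isotopy supported near its trace. It remains to take $L$ large and $t$ close to $\pi/2$.

Now let $\Phi_0=\Id$ and $O_0=\C^n$. Inductively, choose $\sigma_i\in\Ham_c(O_{i-1})$ such that $\Phi_i=\Phi_{i-1}\sigma_i$ maps $Z$ to a set of diameter less than $1/i$. Then choose an open neighbourhood $O_i\subset O_{i-1}$ of $Z$, within distance $1/i$ of $Z$, such that $\Phi_i(O_i)$ also has diameter less than $1/i$. For $i'\geq i$ we have $\Phi_{i'}=\Phi_i$ outside $O_i$, and $\Phi_{i'}(O_i)=\Phi_i(O_i)$. So $\Phi=\lim\Phi_i$ is as required.
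\end{proof}

\begin{prop}\label{swindle}
Some element of $\Ham_c(\C^n)$ with non-zero Calabi invariant is a product of commutators of elements of $\Hambar_c(\C^n)$.
\end{prop}

\begin{proof}
Let $r_j=2^{-j}$, for $j\geq j_0$ with $j_0$ large. The Euclidean radii $\varrho_j$ of the discs $D(r_j^{1/n})$ decrease geometrically. Let $\mathsf T_j$ be the translation by $L\varrho_j$ in the direction of $\operatorname{Re}z_2$, and let $U_j$ be the convex hull of $\mathsf T_jV_{r_j}\cup\mathsf T_{j+1}V_{r_{j+1}}$. For a large constant $L$, the sets $\mathsf T_jV_{r_j}$ are pairwise disjoint, the closure of $U_j$ misses $Z$, and $U_j\cap U_{j'}=\emptyset$ when $|j-j'|\geq2$. The sets $U_j$ approach $Z$, so the sets $\Phi(U_j)$ converge to a point.

Let $\psi_j\in\Ham_c(\C^n)$ be the map $\phi_{r_j}$ transported by $\Phi\circ\mathsf T_j$. The $\psi_j$ have disjoint supports and Calabi invariant $n!$. Inside the convex set $U_j$, the translates of $\phi_{r_{j+1}}$ by $\mathsf T_j$ and by $\mathsf T_{j+1}$ are conjugate. So, by Proposition \ref{scale},
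$$\psi_j\psi_{j+1}^{-1}=\prod_{i=1}^{K}[a_{ij},b_{ij}],\qquad a_{ij},b_{ij}\in\Ham_c(\Phi(U_j)),$$
with $K$ independent of $j$.

When $j$ runs through the integers of one parity, the sets $\Phi(U_j)$ are disjoint and converge to a point. Hence the infinite products $\prod_ja_{ij}$ and $\prod_jb_{ij}$ converge uniformly to elements of $\Hambar_c(\C^n)$. Therefore
$$\psi_{j_0}=\prod_{j\text{ even}}\big(\psi_j\psi_{j+1}^{-1}\big)\ \prod_{j\text{ odd}}\big(\psi_j\psi_{j+1}^{-1}\big)$$
is a product of $2K$ commutators in this group.
\end{proof}

\subsection{Normal subgroups}

We conclude with the usual double commutator argument. Let $\G$ be as in Theorem \ref{main}. Choose $u\in\G$ and a Darboux ball $B\subset M$ which is displaced by $u$. For $a,b\in\Hambar_c(B)$ we have
$$[a,b]=[a,[b,u]]\in\G.$$
So $\G$ contains the commutator subgroup of $\Hambar_c(B)$. In particular it meets the simple group $\ker\Cal\subset\Ham_c(M)$ non-trivially, and therefore contains it.

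The group $\G$ also contains all sufficiently small rescalings of the map given by Proposition \ref{swindle}. Their Calabi invariants fill an interval, hence generate $\R$. Thus $\Ham_c(M)\subset\G$.

In particular $[\G,\G]$ is non-trivial. It is again normalised by $\Hambar_c(M)$, so the same argument gives $\Ham_c(M)\subset[\G,\G]$. This proves Theorem \ref{main}. $\quad\Box$

\section{Examples in $\R^{2n}$}
\subsection{A loop with non-zero Calabi invariant}\label{sec loop}

We prove assertions 3 and 4 of Corollary \ref{cor}. Let $(\psi_t)$ be a smooth Hamiltonian isotopy of $B$ with $\Cal(\psi_1)=1$. By Theorem \ref{main}, $\psi_1$ is a product of commutators of hameomorphisms. Choose $C^0$-Hamiltonian isotopies ending at these hameomorphisms, and smooth approximations $\alpha_i^\nu,\beta_i^\nu$ of them. The paths
$$\gamma^\nu=\psi\,\Big(\prod_i[\alpha_i^\nu,\beta_i^\nu]\Big)^{-1}$$
converge uniformly, and so do their Hamiltonians. Moreover $\gamma_1^\nu\to\Id$, while $\Cal(\gamma_1^\nu)=1$ for all $\nu$. The limit is the loop of assertion 3.

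Suppose that functions $c_k$ as in assertion 4 exist. The sequence $(\gamma_1^\nu)$ is Cauchy for Hofer's distance. So there are numbers $\eps_\nu\to0$ with
$$|c_k(\gamma_1^\nu)-c_k(\gamma_1^{\nu'})|\leq\eps_\nu\qquad\text{for all $k$ and all $\nu'\geq\nu$.}$$
Letting $\nu'\to\infty$ and then $k\to\infty$ gives $1=|\Cal(\gamma_1^\nu)-\Cal(\Id)|\leq\eps_\nu$, which is false for large $\nu$.

\subsection{Packings by monotone tori}

Apply Theorem \ref{packing} to the circle $\Gamma=\partial D(1)$, for which $\eps\leq Cw$, and choose $w$ so that the bound on the $a_i$ equals a given large number $R$. Any compact subset of $\prod D(a_i)$ has $\prod\lfloor R/a_i\rfloor$ disjoint Hamiltonian images in $D(R)^d$. This gives at least $cR^{d-1+1/\theta}$ disjoint images of $\Gamma\times\Db(1)^{d-1}$.

As a consequence, \emph{for every $s>0$ and every sufficiently large $d$, the polydisc $D(R)^d$ contains at least $R^{d+s}$ pairwise disjoint Hamiltonian images of the monotone torus $(\partial D(1))^d$, for all large $R$.}

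\begin{remark}
The product tori with integral periods in $D(R)^d$ number about $R^d$. Hind and Kerman \cite{hk} showed, in dimension four, that this standard family is not a maximal packing by integral tori. In large dimensions it does not even have the right order of growth.
\end{remark}

\begin{thebibliography}{99}

\bibitem{banyaga} A. Banyaga. Sur la structure du groupe des diff\'eomorphismes qui pr\'eservent une forme symplectique. \emph{Comment. Math. Helv.} 53 (1978).

\bibitem{bo} L. Buhovsky and E. Opshtein. Some quantitative results in $C^0$ symplectic geometry. \emph{Invent. Math.} 205 (2016).

\bibitem{bip} D. Burago, S. Ivanov and L. Polterovich. Conjugation-invariant norms on groups of geometric origin. In \emph{Groups of diffeomorphisms}, Adv. Stud. Pure Math. 52 (2008).

\bibitem{chmss1} D. Cristofaro-Gardiner, V. Humili\`ere, C. Y. Mak, S. Seyfaddini and I. Smith. Quantitative Heegaard Floer cohomology and the Calabi invariant. \emph{Forum Math. Pi} 10 (2022).

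\bibitem{chmss2} D. Cristofaro-Gardiner, V. Humili\`ere, C. Y. Mak, S. Seyfaddini and I. Smith. Subleading asymptotics of link spectral invariants and homeomorphism groups of surfaces. arXiv:2206.10749.

\bibitem{chs} D. Cristofaro-Gardiner, V. Humili\`ere and S. Seyfaddini. Proof of the simplicity conjecture. \emph{Ann. of Math.} 199 (2024).

\bibitem{edt1} O. Edtmair. Smooth perfectness of Hamiltonian diffeomorphism groups. arXiv:2509.16327.

\bibitem{edt2} O. Edtmair. Packing stability and the subleading asymptotics of symplectic Weyl laws. arXiv:2509.15390.

\bibitem{es} O. Edtmair and S. Seyfaddini. A universal extension of helicity to topological flows. arXiv:2508.10609.

\bibitem{hk} R. Hind and E. Kerman. Packing Lagrangian tori. \emph{Geom. Topol.} 28 (2024).

\bibitem{hum} V. Humili\`ere. The Calabi invariant for some groups of homeomorphisms. arXiv:0811.3133.

\bibitem{km} A. Kriegl and P. Michor. \emph{The convenient setting of global analysis}. Math. Surveys Monogr. 53, Amer. Math. Soc., 1997.

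\bibitem{lm} F. Lalonde and D. McDuff. Hofer's $L^\infty$-geometry: energy and stability of Hamiltonian flows, II. \emph{Invent. Math.} 122 (1995).

\bibitem{leroux} F. Le Roux. Simplicity of $\mathrm{Homeo}(\mathbb D^2,\partial\mathbb D^2,\mathrm{Area})$ and fragmentation of symplectic diffeomorphisms. \emph{J. Symplectic Geom.} 8 (2010).

\bibitem{mss} C. Y. Mak, S. Seyfaddini and I. Smith. Orbifold Floer spectral invariants, symmetric product links and Weyl laws. arXiv:2512.00454.

\bibitem{om} Y.-G. Oh and S. M\"uller. The group of Hamiltonian homeomorphisms and $C^0$-symplectic topology. \emph{J. Symplectic Geom.} 5 (2007).

\bibitem{openai} OpenAI. Symplectic ball packings in higher dimensions. Preprint, 2026, github.com/openai/math.

\bibitem{traynor} L. Traynor. Symplectic packing constructions. \emph{J. Differential Geom.} 42 (1995).

\bibitem{usher} M. Usher. Graphicality, $C^0$ convergence, and the Calabi homomorphism. arXiv:1608.01303.

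\end{thebibliography}
\end{document}
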